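\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\overline{B}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Heat kernels for diffusions without symmetry]%
{Harnack inequalities and two-sided bounds of heat kernels for diffusions
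without symmetry via a coupling of exit times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an \emph{arbitrary} diffusion on a proper geodesic space satisfies
the parabolic Harnack inequality with walk dimension $\beta>1$ if and only if it
satisfies the elliptic Harnack inequality and its mean exit times from balls of
radius $r$ are comparable to $r^{\beta}$. These properties are also equivalent to
two-sided sub-Gaussian heat kernel bounds with respect to some doubling measure.
\emph{No symmetry, sector condition or reference measure is assumed}: the measure
and the heat kernel are constructed in the proof, and assumptions within an open
set suffice for conclusions within that set. The main tool is a coupling of exit
times, which takes the place of the spectral theorem. We also show that every
$\beta\in(1,2)$, a range forbidden to symmetric diffusions, occurs at large scales.
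\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(M,d)$ be a geodesic metric space whose closed balls are compact, and let
$X=(\{X_{t}\}_{t\geq0},\{\PP_{x}\}_{x\in M})$ be a conservative diffusion on $M$.
We ask when there is a measure $\mu$ with respect to which $X$ has a heat kernel
$p_{t}(x,y)$ satisfying
\begin{multline}\label{eq:HK-intro}
\frac{c_{1}}{\mu(B(x,t^{1/\beta}))}
 \exp\biggl(-c_{2}\Bigl(\frac{d(x,y)^{\beta}}{t}\Bigr)^{\frac{1}{\beta-1}}\biggr)
\leq p_{t}(x,y)\\
\leq\frac{c_{3}}{\mu(B(x,t^{1/\beta}))}
 \exp\biggl(-c_{4}\Bigl(\frac{d(x,y)^{\beta}}{t}\Bigr)^{\frac{1}{\beta-1}}\biggr),
\end{multline}
where $\beta\in(1,\infty)$ and $B(x,r)$ is the open ball with center $x$ and radius $r$.

For \emph{symmetric} diffusions the answer is known. The Gaussian case $\beta=2$
was characterized on Riemannian manifolds by Grigor'yan \cite{Gri} and Saloff-Coste
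\cite{Sal}. Values $\beta>2$ arise on fractals, as shown by Barlow and Perkins
\cite{BP} and by Barlow and Bass \cite{BB}. The basic general result is due to
Grigor'yan and Telcs \cite{GT02,GT12}: if the symmetrizing measure is doubling, then
\eqref{eq:HK-intro} is equivalent to the \emph{elliptic Harnack inequality} together
with the comparability of mean exit times from balls to $r^{\beta}$.
It is also equivalent to the \emph{parabolic Harnack inequality} \cite{HS,BGK}.
Further criteria have been found recently, among them Eriksson-Bique's solution of
the resistance conjecture \cite{EB} and the theorem of Li and Sun \cite{LiSun} on
near-diagonal lower bounds. All these results concern symmetric Dirichlet forms.
Symmetry enters the theorem of Grigor'yan and Telcs at two decisive points.
The existence and the on-diagonal bound of the heat kernel come from a Faber--Krahn
inequality. The passage from elliptic to parabolic regularity rests on a bound for
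$\partial_{t}p_{t}$ given by the spectral theorem.

Without symmetry, two-sided bounds are known for particular classes of processes.
One class consists of Dirichlet forms whose antisymmetric part is controlled by the
symmetric part; see \cite{Stu,LS,Lie}. Another consists of uniformly elliptic
operators in non-divergence form on $\mathbb{R}^{n}$. For these the parabolic
Harnack inequality is due to Krylov and Safonov \cite{KS}, and Escauriaza \cite{Esc}
proved \eqref{eq:HK-intro} with $\mu$ given by a positive solution of the adjoint
equation. For a general diffusion the closest result known to us is that of
Grigor'yan and Kajino \cite{GK}. They showed, without symmetry and under hypotheses
confined to an open set, that an on-diagonal upper bound and an exit probability
estimate imply the off-diagonal upper bound. There the measure and the on-diagonal
bound have to be supplied, and no lower bound is obtained.

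In this paper we show that \emph{symmetry can be removed from the theorem of
Grigor'yan and Telcs altogether}, and that the measure need not be given in advance.
Here is the simplest form of our main result (Theorem \ref{thm:global}).
We write $\tau_{B}$ for the exit time of $X$ from $B$; caloric functions are defined
by the usual mean value property (Definition \ref{dfn:caloric}).

\begin{theorem}\label{thm:intro}
Let $(M,d)$ be an unbounded geodesic metric space whose closed balls are compact,
let $X$ be a conservative diffusion on $M$ and let $\beta\in(1,\infty)$.
Then the following three statements are equivalent.
\begin{itemize}[align=left,leftmargin=*]
\item[\textup{(1)}] There is $C\geq1$ such that for every ball $B=B(x,r)$ and all
$y,z\in B(x,\frac r2)$,
\begin{gather*}
\PP_{y}[X_{\tau_{B}}\in\cdot\,]\leq C\,\PP_{z}[X_{\tau_{B}}\in\cdot\,],
 \tag*{\textup{(H)}}\\
C^{-1}r^{\beta}\leq\EE_{x}[\tau_{B}]\leq Cr^{\beta}.\tag*{\textup{(E)}$_{\beta}$}
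\end{gather*}
\item[\textup{(2)}] There are $C\geq1$ and $\delta\in(0,1)$ such that every
non-negative caloric function $u$ in $(0,4r^{\beta}]\times B(x,r)$ satisfies
\[
\sup_{[r^{\beta},2r^{\beta}]\times B(x,\delta r)}u
 \leq C\inf_{[3r^{\beta},4r^{\beta}]\times B(x,\delta r)}u.
 \tag*{\textup{(PHI)}$_{\beta}$}
\]
\item[\textup{(3)}] $X$ has a heat kernel satisfying \eqref{eq:HK-intro} with respect
to some doubling measure $\mu$.
\end{itemize}
If they hold, then $X$ has a non-zero invariant Radon measure, unique up to a constant
factor. It can be taken as $\mu$, and the heat kernel is then jointly continuous.
\end{theorem}

Statement (1) involves only the distribution of the \emph{place} of exit and the
\emph{mean} of the time of exit. It says nothing about the position of $X$ at a fixed
time, so even the absolute continuity of the transition function is part of the
conclusion. The implications from (1) are \emph{localized} in the sense of \cite{GK}.
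If (H) and (E)$_{\beta}$ hold only for balls in an open set $U$, then the parabolic
Harnack inequality holds in $U$ (Theorem \ref{thm:PHI}), and the global heat kernel
exists and satisfies \eqref{eq:HK-intro} well inside $U$ for short times
(Theorem \ref{thm:local}). A further consequence is that (1) passes from $X$ to its
time reversal (Corollary \ref{cor:dual}).

The class of diffusions described by Theorem \ref{thm:intro} contains behavior that
no symmetric diffusion has. For symmetric diffusions such bounds force
$\beta\geq2$, over any range of scales \cite{Mur}. We prove in
Theorem \ref{thm:example} that without symmetry \emph{every $\beta\in(1,2)$ occurs at
large scales}. The remaining restrictions cannot be dropped. Uniform motion on
$\mathbb{R}$ satisfies (H) and (E)$_{1}$ but has no heat kernel, and it also satisfies
(H) and (E)$_{\beta}$ for the non-geodesic metric $|x-y|^{1/\beta}$ for every $\beta>1$.

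The proof has two new steps. The first (Lemma \ref{lem:hit}) shows that $X$ can reach
any nearby ball. We propagate (H) along a chain of $n$ small balls. Leaving all of them
takes time of order $n^{1-\beta}$, which is negligible precisely because $\beta>1$.
The second (Theorem \ref{thm:time}) is a modulus of continuity in time, in total
variation, for the transition function. Two copies of $X$ can be made to leave a ball
\emph{at the same place but at different times}, the difference of the times being
symmetric and non-degenerate. Repeating this in balls whose size is adapted to the
current time lag drives the lag to zero. The idea is related to the couplings of
Ornstein and Mineka for random walks (see \cite{Lin}), and we implement it by doubling
the time variable in the manner of Ishii and Lions \cite{IL}. The later steps adapt
known arguments. We pass from oscillation estimates to the Harnack inequality as in
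\cite{KS,FS}, normalize by an adjoint solution as in \cite{Bau,Esc}, and obtain
off-diagonal upper bounds from \cite{GK}.

Section \ref{sec:basics} contains the definitions and the results we quote.
Hitting estimates are proved in Section \ref{sec:hitting} and time regularity in
Section \ref{sec:time}. Section \ref{sec:PHI} combines them into the parabolic Harnack
inequality. In Section \ref{sec:HK} we construct the measure, prove the heat kernel
bounds and establish the converse implications. Section \ref{sec:examples} gives examples.

\begin{notation}
The following conventions are used throughout.
\begin{itemize}[align=left,leftmargin=*]
\item[(1)] $\cB(x,r):=\{y\in M\mid d(x,y)\leq r\}$, $a\wedge b:=\min\{a,b\}$,
$a^{+}:=\max\{a,0\}$ and $\osc_{Q}u:=\sup_{Q}u-\inf_{Q}u$.
\item[(2)] An inequality between measures is meant to hold on every Borel set.
Given a measure $\mu$, we set $V(x,r):=\mu(B(x,r))$.
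\item[(3)] The letters $c,C$ denote positive constants that may change from line to
line. Unless stated otherwise, all constants depend only on those in the hypotheses in force.
\end{itemize}
\end{notation}

\section{Basics on diffusions and caloric functions}\label{sec:basics}

\emph{From now on $(M,d)$ is a geodesic metric space whose closed balls are compact,
and $X$ is a conservative diffusion on $M$}, that is, a Hunt process with continuous
paths and infinite life time. We realize $X$ on $C([0,\infty),M)$, with shifts
$\theta_{t}$ and with $x\mapsto\PP_{x}$ Borel measurable. For open $D$ and closed $F$ set
$\tau_{D}:=\inf\{t\geq0\mid X_{t}\notin D\}$, $\sigma_{F}:=\tau_{M\setminus F}$, and
\[
\cP_{t}(x,A):=\PP_{x}[X_{t}\in A],\qquad
\cP^{D}_{t}(x,A):=\PP_{x}[X_{t}\in A,\,t<\tau_{D}].
\]
These kernels act on functions from the left and on measures from the right.
They are related by the Dynkin--Hunt formula
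\begin{equation}\label{eq:DH}
\cP_{t}(x,A)=\cP^{D}_{t}(x,A)
 +\EE_{x}\bigl[\ind{\{\tau_{D}\leq t\}}\cP_{t-\tau_{D}}(X_{\tau_{D}},A)\bigr].
\end{equation}

\emph{We also fix a homeomorphism $\Psi$ of $[0,\infty)$ such that, for some
$c_{\Psi}\geq1$ and $1<\beta_{1}\leq\beta_{2}$,}
\begin{equation}\label{eq:Psi}
c_{\Psi}^{-1}\Bigl(\frac Rr\Bigr)^{\beta_{1}}\leq\frac{\Psi(R)}{\Psi(r)}
 \leq c_{\Psi}\Bigl(\frac Rr\Bigr)^{\beta_{2}},\qquad 0<r\leq R.
\end{equation}
Set $\Phi(R,t):=\sup_{r>0}\{R/r-t/\Psi(r)\}$. The function $\Phi(\cdot,t)$ is finite,
convex and non-decreasing on $[0,\infty)$ and vanishes at $0$. For $a\geq1$ we have
\begin{equation}\label{eq:Phi}
a\Phi(R,t)\leq\Phi(aR,t),\qquad\Phi(R,\Psi(r))\geq\frac Rr-1,\qquad
\sup_{r>0}\Phi(ar,\Psi(r))<\infty;
\end{equation}
see \cite[Lemma 5.7]{GK}. If $\Psi(r)=r^{\beta}$, then $\Phi(R,t)$ is a constant multiple
of $(R^{\beta}/t)^{1/(\beta-1)}$.

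\begin{definition}\label{dfn:caloric}
Let $I\subset\mathbb{R}$ be an interval and let $D\subset M$ be open. A bounded Borel
function $u$ on $I\times D$ is \emph{caloric} if
\[
u(t,x)=\EE_{x}[u(t-S,X_{S})],\qquad S:=(t-s)\wedge\tau_{B},
\]
for all $s<t$ in $I$, all balls $B$ whose closure lies in $D$, and all $x\in B$.
\end{definition}

By the strong Markov property, $\cP_{t}(x,A)$ is caloric in $(0,\infty)\times M$, while
$\PP_{x}[\tau_{D}>t]$ and $\PP_{x}[X_{\tau_{D}}\in A]$ are caloric in $\mathbb{R}\times D$.
Here and below, events involving $X_{\tau_{D}}$ include the requirement $\tau_{D}<\infty$.

\begin{definition}\label{dfn:conditions}
For an open set $U\subset M$ we consider the following conditions. Each is required for
all balls $B=B(x,r)\subset U$, with constants independent of the ball.
\begin{itemize}[align=left,leftmargin=*]
\item[(H)$^{U}$] $\PP_{y}[X_{\tau_{B}}\in\cdot\,]\leq C_{H}\PP_{z}[X_{\tau_{B}}\in\cdot\,]$
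for all $y,z\in B(x,\frac r2)$, where $C_{H}\geq1$.
\item[(E)$^{U}_{\Psi}$] $C_{E}^{-1}\Psi(r)\leq\EE_{x}[\tau_{B}]\leq C_{E}\Psi(r)$.
\item[(PHI)$^{U}_{\Psi}$] If $u\geq0$ is caloric in $(0,4\Psi(r)]\times B$, then
$u(s,y)\leq C_{P}u(t,z)$ for all $y,z\in B(x,\delta r)$, $s\in[\Psi(r),2\Psi(r)]$ and
$t\in[3\Psi(r),4\Psi(r)]$, where $\delta\in(0,1)$.
\end{itemize}
\end{definition}

We use three results of \cite{GK}. None of them requires symmetry; see
\cite[Remarks 5.5, 6.1 and 7.1]{GK}. The first is \cite[Proposition 5.6]{GK}:
if $\cP_{t}(x,dy)\leq H_{t}(x,y)\mu(dy)$ for all $(t,x)$, with $H$ Borel and $\mu$
$\sigma$-finite, then $\cP_{t}(x,\cdot)$ has a jointly Borel density bounded by $H$.
The second gives the following lemma.

\begin{lemma}\label{lem:exit}
Assume \textup{(E)}$^{U}_{\Psi}$. Then for some $C,\gamma>0$,
\begin{equation}\label{eq:P}
\PP_{x}[\tau_{B(x,r)}\leq t]\leq C\exp(-\Phi(\gamma r,t))
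\qquad\text{whenever }B(x,r)\subset U\text{ and }t>0.
\end{equation}
In particular, for every $\kappa>0$ there is $\eta>0$ such that
$\PP_{x}[\tau_{B(x,r)}\leq\eta\Psi(r)]\leq\kappa$ whenever $B(x,r)\subset U$.
\end{lemma}

\begin{proof}
Let $B':=B(x,\frac r3)$. For $y\in B'$ we have $B'\subset B(y,\frac{2r}3)\subset U$, so
$\EE_{y}[\tau_{B'}]\leq C_{E}\Psi(r)$. The Markov property gives
$C_{E}^{-1}\Psi(\frac r3)\leq t+C_{E}\Psi(r)\PP_{x}[\tau_{B'}>t]$.
Hence $\PP_{x}[\tau_{B(x,r)}>c\Psi(r)]\geq c$ for all balls in $U$. This last property
implies \eqref{eq:P} by \cite[Theorem 7.2, (2)$\Rightarrow$(6)]{GK}.
\end{proof}

The third is the following special case of \cite[Theorem 6.2]{GK}.

\begin{theorem}[Grigor'yan and Kajino]\label{thm:GK}
Let $\mu$ be a $\sigma$-finite Borel measure on $M$ and let $U_{0}=B(o,\frac12R_{0})$.
Assume that \eqref{eq:P} holds for balls in $U_{0}$, and that for all $x\in U_{0}$ and $r>0$,
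\[
0<V(x,2r)\leq CV(x,r)<\infty,\qquad
\cP^{U_{0}}_{\Psi(r)}(x,\cdot)\leq\frac{C\mu}{V(x,r)}\quad\text{if }r<R_{0}.
\]
Then for all $t>0$ and $x\in M$ the measure $\cP_{t}(x,\cdot)$ has on $B(o,\frac14R_{0})$
a jointly Borel density $p_{t}(x,y)$ with respect to $\mu$. For $t=\Psi(r)$ with $r<R_{0}$
and $y\in B(o,\frac14R_{0})$ it satisfies
\begin{equation}\label{eq:GK}
p_{t}(x,y)\leq
\begin{cases}
C'V(x,r)^{-1}\exp(-\Phi(c'd(x,y),t))&\text{if }x\in U_{0},\\
C'V(y,r)^{-1}\exp(-\Phi(c'R_{0},t))&\text{if }x\notin U_{0}.
\end{cases}
\end{equation}
\end{theorem}

To obtain this form, take $\varepsilon=\frac14$ and $F_{t}(x,y)=C/V(x,\Psi^{-1}(t))$ in
\cite{GK}. The condition (DB)$_{\Psi}$ required there follows from the standard
consequence of doubling
\begin{equation}\label{eq:VD}
\frac{V(x,r)}{V(z,s)}\leq C\Bigl(\frac{r+d(x,z)}{s}\Bigr)^{\alpha},
\qquad x,z\in U_{0},\ 0<s\leq r,
\end{equation}
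which holds for some $\alpha>0$.

\section{Hitting estimates for diffusions}\label{sec:hitting}

\emph{In this section and the next, $U$ is an open set on which \textup{(H)}$^{U}$ and
\textup{(E)}$^{U}_{\Psi}$ hold.} Our first aim is a polynomial lower bound for the
probability of being in a small ball at a prescribed time.

\begin{proposition}\label{prop:G}
The following condition holds.
\begin{itemize}[align=left,leftmargin=*]
\item[\textup{(G)}$^{U}$] There are $\delta\in(0,\frac18)$ and $c_{G},\alpha_{G}>0$ such that
for $B(x,r)\subset U$, $y,z\in B(x,2\delta r)$, $\rho\in(0,\delta r]$ and
$t\in[\frac12\Psi(r),4\Psi(r)]$,
\[
\cP^{B(x,r/2)}_{t}(z,B(y,\rho))\geq c_{G}(\rho/r)^{\alpha_{G}}.
\]
\end{itemize}
\end{proposition}

We need three lemmas. In the symmetric case the first one is usually derived from the
symmetry of the Green function. Here it comes from the assumption $\beta_{1}>1$.

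\begin{lemma}\label{lem:hit}
For each $\varepsilon\in(0,1)$ there is $c>0$ such that, if $B(y,2r)\subset U$ and
$z\in\cB(y,r)$, then
\[
\PP_{z}[\sigma_{\cB(y,\varepsilon r)}<\tau_{B(y,2r)}]\geq c.
\]
\end{lemma}

\begin{proof}
Set $D:=B(y,2r)$ and $F:=\cB(y,\varepsilon r)$. Let $n\geq12$, to be chosen below.
Take equally spaced points $z=z_{0},\dots,z_{n}=y$ on a geodesic and set
$B_{k}:=B(z_{k},4r/n)$. Define stopping times by
\[
S_{0}:=0,\qquad S_{k+1}:=\tau_{B_{k}}+S_{k}\circ\theta_{\tau_{B_{k}}},\qquad0\leq k<n.
\]
Thus $S_{k}$ is the time needed to leave $B_{k-1},\dots,B_{0}$ in this order. A ball is
left instantly if the process is outside it when its turn comes.

For $w\in B_{k}$ we have $B_{k}\subset B(w,8r/n)\subset D$. Hence
$\EE_{w}[\tau_{B_{k}}]\leq C_{E}\Psi(8r/n)$ for every $w\in M$, and by \eqref{eq:Psi},
\begin{equation}\label{eq:Sn}
\EE_{y}[S_{n}]\leq nC_{E}\Psi(8r/n)\leq Cn^{1-\beta_{1}}\Psi(r).
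\end{equation}
For any open set $B$ the map $t\mapsto t+\tau_{B}\circ\theta_{t}$ is non-decreasing.
The map $t\mapsto t+S_{k}\circ\theta_{t}$ is a composition of such maps, and its values
at $0$ and at $\tau_{B_{k}}$ are $S_{k}$ and $S_{k+1}$. Therefore $S_{k}\leq S_{k+1}$.

For $w\in D$ set
\[
u_{k}(w):=\PP_{w}[X_{t}\in F\text{ for some }t\in[S_{k},\tau_{D})].
\]
Then $u_{k}\geq u_{k+1}$. Since the closure of $B_{k}$ lies in $D$, the strong Markov
property gives $u_{k+1}(w)=\EE_{w}[u_{k}(X_{\tau_{B_{k}}})]$. So (H)$^{U}$ for $B_{k}$ yields
\[
u_{k}(z_{k})\geq u_{k+1}(z_{k})\geq C_{H}^{-1}u_{k+1}(z_{k+1}).
\]
Multiplying these inequalities, we obtain
\[
\PP_{z}[\sigma_{F}<\tau_{D}]=u_{0}(z)\geq C_{H}^{-n}u_{n}(y)
 \geq C_{H}^{-n}\PP_{y}[S_{n}<\tau_{B(y,\varepsilon r)}].
\]
By Lemma \ref{lem:exit} there is $\eta=\eta(\varepsilon)$ with
$\PP_{y}[\tau_{B(y,\varepsilon r)}\leq\eta\Psi(r)]\leq\frac14$. By \eqref{eq:Sn} we can
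choose $n=n(\varepsilon)$ with $\PP_{y}[S_{n}>\eta\Psi(r)]\leq\frac14$.
The assertion follows with $c=\frac12C_{H}^{-n}$.
\end{proof}

\begin{lemma}\label{lem:stay}
For each $a>0$ there is $c>0$ such that $\PP_{z}[\tau_{B(y,r)}>a\Psi(r)]\geq c$ whenever
$B(y,r)\subset U$ and $z\in\cB(y,\frac r2)$.
\end{lemma}

\begin{proof}
Let $m(t):=\inf_{z\in\cB(y,r/2)}\PP_{z}[\tau_{B(y,r)}>t]$, so that $m(0)=1$.
By Lemma \ref{lem:hit}, from any $z\in\cB(y,\frac r2)$ the process hits $\cB(y,\frac r4)$
before leaving $B(y,r)$ with probability at least $c$. By Lemma \ref{lem:exit}, with
probability at least $\frac12$ it then stays in $B(y,\frac r2)$ for a further time
$\eta\Psi(r)$, where $\eta>0$ is a constant. Hence
$m(t+\eta\Psi(r))\geq\frac c2m(t)$, and we iterate this $\lceil a/\eta\rceil$ times.
\end{proof}

\begin{lemma}\label{lem:step}
There is $a_{0}\geq1$ with the following property. For each $a\geq a_{0}$ there is
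$c(a)\in(0,1)$ such that, if $B(y,4r)\subset U$, $z\in\cB(y,r)$ and
$t\in[a_{0}\Psi(r),a\Psi(r)]$, then
\[
\cP^{B(y,2r)}_{t}(z,B(y,\tfrac r2))\geq c(a).
\]
\end{lemma}

\begin{proof}
Let $c$ be the constant of Lemma \ref{lem:hit} for $\varepsilon=\frac14$. Since
$B(y,2r)\subset B(z,3r)\subset U$, we can choose $a_{0}$ so that
$\PP_{z}[\tau_{B(y,2r)}>a_{0}\Psi(r)]\leq\frac c2$. With probability at least $\frac c2$
the process then hits $\cB(y,\frac r4)$ before both $\tau_{B(y,2r)}$ and $a_{0}\Psi(r)$.
By Lemma \ref{lem:stay} it stays in $B(y,\frac r2)$ for a further time $a\Psi(r)$ with
probability bounded below in terms of $a$.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop:G}}]
Set $r_{j}:=2^{2-j}\delta r$. By \eqref{eq:Psi} we can fix $\delta\leq\frac1{36}$ such that
$a_{0}\sum_{j\geq0}\Psi(r_{j})\leq\frac12\Psi(r)$. Then $z\in B(y,r_{0})$ and
$B(y,4r_{0})\subset B(x,\frac r2)$. Let $J\geq1$ be the least integer with $r_{J}\leq\rho$.
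Write $t=t_{0}+\dots+t_{J-1}$ with $t_{j}:=a_{0}\Psi(r_{j})$ for $j\geq1$.
Then $t_{0}\in[a_{0}\Psi(r_{0}),a\Psi(r_{0})]$ for a constant $a$.
Applying Lemma \ref{lem:step} successively to $(r_{j},t_{j})$, $0\leq j<J$, we get
\[
\cP^{B(x,r/2)}_{t}(z,B(y,\rho))\geq c(a)c(a_{0})^{J-1}.
\]
As $J\leq\log_{2}(r/\rho)$, this is the required bound.
\end{proof}

\section{Time regularity via a coupling of exit times}\label{sec:time}

This section contains the central estimate of the paper. It bounds the total variation
distance between the laws of the killed process at two different times.

\begin{theorem}\label{thm:time}
There is a constant $K$ with the following property. Let $B(o,2R)\subset U$,
$D:=B(o,R)$ and $T\in(0,\Psi(R)]$. Let $g:M\to[0,1]$ be Borel, and set
$v(t,x):=\cP^{D}_{t}g(x)$ for $t\geq0$ and $v(t,x):=0$ for $t<0$.
Then for all $x\in M$, $t\geq T$ and $t'\in\mathbb{R}$,
\begin{equation}\label{eq:time}
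|v(t,x)-v(t',x)|\leq K\Bigl(\frac{|t-t'|}{T}\Bigr)^{1/2}+2\PP_{x}[\tau_{B(o,R/2)}\leq T].
\end{equation}
\end{theorem}

The proof uses the following coupling.

\begin{proposition}\label{prop:coupling}
There are $\Lambda\geq1$ and $c_{*}>0$ such that for every ball $B=B(x,r)\subset U$ there
are random variables $\tau,\tau',Z$ with the following properties.
\begin{itemize}[align=left,leftmargin=*]
\item[\textup{(1)}] Both $(\tau,Z)$ and $(\tau',Z)$ have the law of
$(\tau_{B},X_{\tau_{B}})$ under $\PP_{x}$.
\item[\textup{(2)}] $\Delta:=\tau-\tau'$ has a symmetric law, $|\Delta|\leq\Lambda\Psi(r)$
and $\EE[\Delta^{2}]\geq c_{*}\Psi(r)^{2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $t_{1}:=2C_{E}\Psi(r)$, so that $\PP_{x}[\tau_{B}\leq t_{1}]\geq\frac12$.
For a Borel set $A$ let $h(w):=\PP_{w}[X_{\tau_{B}}\in A]$. By the Markov property,
(H)$^{U}$ and Lemma \ref{lem:stay},
\[
\PP_{x}[X_{\tau_{B}}\in A,\,\tau_{B}>2t_{1}]
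\geq\EE_{x}\bigl[h(X_{2t_{1}})\ind{\{\tau_{B(x,r/2)}>2t_{1}\}}\bigr]\geq q\,h(x)
\]
for a constant $q>0$. Since $A$ is arbitrary,
\begin{equation}\label{eq:cond}
\PP_{x}[\tau_{B}>2t_{1}\mid X_{\tau_{B}}]\geq q\qquad\PP_{x}\text{-a.s.}
\end{equation}

Let $Z$ have the law of $X_{\tau_{B}}$. Given $Z$, let $\tau_{1},\tau_{2}$ be independent,
each with the conditional law of $\tau_{B}$ given $X_{\tau_{B}}=Z$. By \eqref{eq:cond},
$\PP[\tau_{1}\leq t_{1},\,\tau_{2}>2t_{1}]\geq\frac q2$. With $\Lambda:=1+4C_{E}/q$ we also
have $\PP[\tau_{2}>\Lambda\Psi(r)]\leq\frac q4$. Hence
\begin{equation}\label{eq:spread}
\PP[t_{1}<\tau_{2}-\tau_{1}\leq\Lambda\Psi(r)]\geq q/4.
\end{equation}
Set $\tau:=\tau_{1}$. Set $\tau':=\tau_{2}$ if $|\tau_{1}-\tau_{2}|\leq\Lambda\Psi(r)$, and
$\tau':=\tau_{1}$ otherwise. The law of $(\tau_{1},\tau_{2},Z)$ is unchanged when
$\tau_{1}$ and $\tau_{2}$ are exchanged. This gives (1) and the symmetry of $\Delta$,
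and \eqref{eq:spread} gives the lower bound for $\EE[\Delta^{2}]$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:time}}]
For fixed $t,t',x$, the left-hand side of \eqref{eq:time} compares the integrals of $g$
against two finite measures on $D$. By approximation in $L^{1}$ of their sum, we may
assume that $g$ is continuous with compact support in $D$. By \eqref{eq:P} and the uniform
continuity of $g$, we then have $\sup_{M}|\cP^{D}_{s}g-g|\to0$ as $s\downarrow0$.
Together with the semigroup property this gives
\begin{equation}\label{eq:apriori}
\lim_{s\downarrow0}\ \sup\bigl\{|v(t,x)-v(t',x)|\bigm|
 x\in M,\ t,t'\geq0,\ |t-t'|\leq s\bigr\}=0.
\end{equation}
Only this qualitative statement is needed; its rate may depend on $g$.
If $B$ is a ball with closure in $D$, $x\in B$ and $t\geq0$, then by the strong Markov property,
\begin{equation}\label{eq:mean}
0\leq v(t,x)-\EE_{x}[v(t-\tau_{B},X_{\tau_{B}})]\leq\PP_{x}[\tau_{B}>t].
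\end{equation}

Set $D':=B(o,\frac R2)$ and
\[
\varphi(t,x):=1-T^{-1}\EE_{x}[\tau_{D'}\wedge t^{+}\wedge T]\in[0,1].
\]
For $t\geq T$ we have $\varphi(t,x)\leq\PP_{x}[\tau_{D'}\leq T]$. If $\varphi(t,x)<\frac12$,
then $t>\frac T2$ and $x\in D'$. Moreover, the inequalities
$\tau_{D'}\leq\tau_{B}+\tau_{D'}\circ\theta_{\tau_{B}}$ and
$t^{+}\leq\tau_{B}+(t-\tau_{B})^{+}$ imply
\begin{equation}\label{eq:barrier}
\EE_{x}[\varphi(t-\tau_{B},X_{\tau_{B}})]\leq\varphi(t,x)+T^{-1}\EE_{x}[\tau_{B}].
\end{equation}
For $K\geq2$, to be chosen, define on $\mathbb{R}\times\mathbb{R}\times M$
\[
G(t,t',x):=|v(t,x)-v(t',x)|-K\bigl(|t-t'|/T\bigr)^{1/2}-2\varphi(t,x).
\]
It suffices to prove that $G^{*}:=\sup G$ is not positive. Note that $G^{*}\leq1$.

Suppose that $G^{*}>0$. Consider any point with $G(t,t',x)>\frac12G^{*}$, and set $s:=t-t'$.
Then $\varphi(t,x)<\frac12$ and $|s|<T/K^{2}$, so that $x\in D'$ and $t\wedge t'>\frac T4$.
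By \eqref{eq:apriori} we have $|s|\geq s_{0}$ for some $s_{0}>0$ independent of the point.
Define $r$ by $\Lambda\Psi(r)=|s|$. If $K$ is large enough, then $r\leq\frac R4$ by
\eqref{eq:Psi}, so the closure of $B:=B(x,r)$ lies in $D$. Let $\tau,\tau',Z,\Delta$ be given
by Proposition \ref{prop:coupling} for $B$. Then $\EE[\tau]\leq C_{E}|s|$ and $|\Delta|\leq|s|$.

We compare each of the three terms of $G$ at $(t,t',x)$ with its mean at
$(t-\tau,t'-\tau',Z)$. By \eqref{eq:mean} and Markov's inequality,
\[
|v(t,x)-v(t',x)|\leq\EE\bigl[|v(t-\tau,Z)-v(t'-\tau',Z)|\bigr]+8C_{E}|s|/T.
\]
Next, $\frac12(\sqrt{1+a}+\sqrt{1-a})\leq1-a^{2}/8$ for $|a|\leq1$. Since $\Delta$ is symmetric,
\[
\EE\bigl[|s-\Delta|^{1/2}\bigr]\leq|s|^{1/2}\Bigl(1-\frac{\EE[\Delta^{2}]}{8s^{2}}\Bigr)
 \leq|s|^{1/2}\Bigl(1-\frac{c_{*}}{8\Lambda^{2}}\Bigr).
\]
The third term is controlled by \eqref{eq:barrier}. Adding the three estimates and using
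$|s|/T\leq(|s|/T)^{1/2}$, we find
\[
G(t,t',x)\leq\EE[G(t-\tau,t'-\tau',Z)]
 -\Bigl(\frac{c_{*}K}{8\Lambda^{2}}-10C_{E}\Bigr)\Bigl(\frac{|s|}{T}\Bigr)^{1/2}.
\]
Choose $K$ so large that the coefficient in parentheses is at least $1$. Then
$G\leq G^{*}-(s_{0}/T)^{1/2}$ at every point where $G>\frac12G^{*}$.
This contradicts the definition of $G^{*}$.
\end{proof}

\section{Localized parabolic Harnack inequality}\label{sec:PHI}

We now prove the first of our main theorems.

\begin{theorem}\label{thm:PHI}
For any open set $U\subset M$, the conditions \textup{(H)}$^{U}$ and
\textup{(E)}$^{U}_{\Psi}$ imply \textup{(PHI)}$^{U}_{\Psi}$.
\end{theorem}

This is the combination of Proposition \ref{prop:G} with the two propositions below.
Set $Q(t,x,r):=(t-\Psi(r),t]\times B(x,r)$.

\begin{proposition}\label{prop:O}
\textup{(H)}$^{U}$ and \textup{(E)}$^{U}_{\Psi}$ imply the following condition.
\begin{itemize}[align=left,leftmargin=*]
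\item[\textup{(O)}$^{U}$] There are $\delta_{1},\lambda\in(0,1)$ such that, if
$B(x,r)\subset U$ and $u$ is caloric in $Q(t_{0},x,r)$, then
\[
\osc_{Q(t_{0},x,\delta_{1}r)}u\leq\lambda\osc_{Q(t_{0},x,r)}u.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $0\leq u\leq1$, and we bound the left-hand side by $1-(2C_{H})^{-1}$.
Set $R:=\frac r2$, $D:=B(x,R)$ and $\kappa:=(16C_{H})^{-1}$. By Lemma \ref{lem:exit} there is a
constant $\eta\in(0,\frac14]$ such that, with $T:=\eta\Psi(R)$,
\[
\PP_{y}[\tau_{B(x,R/2)}\leq2T]\leq\kappa\qquad\text{for all }y\in\cB(x,\tfrac R4).
\]
Let $v$ be as in Theorem \ref{thm:time} with $o=x$ and $g:=u(t_{0}-2T,\cdot)\ind{D}$.
Let $\delta_{1}\leq\frac1{16}$ be so small that $\Psi(\delta_{1}r)\leq T$. Set
\[
B:=B(x,2\delta_{1}r),\qquad h(y):=\EE_{y}[v(2T,X_{\tau_{B}})]\in[0,1].
\]

Let $(t,y)\in Q(t_{0},x,\delta_{1}r)$ and $s:=t-t_{0}+2T\in[T,2T]$. As $u$ is caloric,
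\[
0\leq u(t,y)-v(s,y)\leq\PP_{y}[\tau_{D}\leq2T]\leq\kappa.
\]
We have $\EE_{y}[\tau_{B}]\leq C\Psi(\delta_{1}r)$, $|2T-s|\leq\Psi(\delta_{1}r)$ and
$X_{\tau_{B}}\in\cB(x,\frac R4)$. Hence \eqref{eq:mean}, \eqref{eq:time} and Jensen's inequality give
\begin{align*}
|v(s,y)-h(y)|&\leq\PP_{y}[\tau_{B}>T]
 +\EE_{y}\bigl[|v(s-\tau_{B},X_{\tau_{B}})-v(2T,X_{\tau_{B}})|\bigr]\\
&\leq C\bigl(\Psi(\delta_{1}r)/T\bigr)^{1/2}+2\kappa.
\end{align*}
This is at most $3\kappa$ for a sufficiently small constant $\delta_{1}$. Thus
$|u(t,y)-h(y)|\leq4\kappa$ on $Q(t_{0},x,\delta_{1}r)$. Finally, (H)$^{U}$ for $B$ gives
$\osc_{B(x,\delta_{1}r)}h\leq1-C_{H}^{-1}$. The oscillation of $u$ on
$Q(t_{0},x,\delta_{1}r)$ is therefore at most $1-C_{H}^{-1}+8\kappa=1-(2C_{H})^{-1}$.
\end{proof}

\begin{proposition}\label{prop:GO}
\textup{(G)}$^{U}$ and \textup{(O)}$^{U}$ imply \textup{(PHI)}$^{U}_{\Psi}$.
\end{proposition}

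\begin{proof}
This is a classical argument; compare \cite{KS,FS}. Let $\delta$ be as in (G)$^{U}$, let
$B(x,r)\subset U$, and let $u\geq0$ be caloric in $(0,4\Psi(r)]\times B(x,r)$.
Fix $t\in[3\Psi(r),4\Psi(r)]$, $z\in B(x,\delta r)$ and $m>u(t,z)$. Set
$N(\rho):=c_{G}^{-1}m(r/\rho)^{\alpha_{G}}$. Since
$u(t,z)\geq\cP^{B(x,r/2)}_{t-s}(u(s,\cdot))(z)$, (G)$^{U}$ gives
\begin{equation}\label{eq:inf}
\inf_{B(y,\rho)}u(s,\cdot)\leq N(\rho)\qquad\text{for }
 s\in[\tfrac12\Psi(r),2\Psi(r)],\ y\in B(x,2\delta r),\ \rho\leq\delta r.
\end{equation}
Choose $j$ with $\lambda^{-j}>2^{\alpha_{G}+1}$ and set $L:=\delta_{1}^{-j}$. Let
$\rho_{n}:=2^{-n}\varepsilon r$, where the constant $\varepsilon$ is so small that
$\sum_{n\geq0}L\rho_{n}\leq\delta r$ and $\sum_{n\geq0}\Psi(L\rho_{n})\leq\frac14\Psi(r)$.

Suppose that $u(s_{0},y_{0})\geq2N(\rho_{0})$ for some $s_{0}\in[\Psi(r),2\Psi(r)]$ and
$y_{0}\in B(x,\delta r)$. We construct inductively points with
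$u(s_{n},y_{n})\geq2N(\rho_{n})$. Given $(s_{n},y_{n})$, \eqref{eq:inf} shows that the
oscillation of $u$ on $Q(s_{n},y_{n},\rho_{n})$ is at least $\frac12u(s_{n},y_{n})$.
By $j$ applications of (O)$^{U}$, its oscillation on $Q(s_{n},y_{n},L\rho_{n})$ exceeds
$2^{\alpha_{G}}u(s_{n},y_{n})$. As $u\geq0$, this cylinder contains a point
$(s_{n+1},y_{n+1})$ with
$u(s_{n+1},y_{n+1})\geq2^{\alpha_{G}}u(s_{n},y_{n})\geq2N(\rho_{n+1})$.
By the choice of $\varepsilon$, all these cylinders lie in
$[\frac12\Psi(r),2\Psi(r)]\times B(x,2\delta r)$, so the construction continues indefinitely.
This contradicts the boundedness of $u$. Hence
$u(s_{0},y_{0})<2c_{G}^{-1}\varepsilon^{-\alpha_{G}}m$ for all such $(s_{0},y_{0})$,
and we let $m\downarrow u(t,z)$.
\end{proof}

We record two consequences. First, (O)$^{U}$ implies that caloric functions are continuous
over $U$. Second, applying (PHI)$^{U}_{\Psi}$ to time shifts of $\cP_{t}(\cdot,A)$ gives
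$\cP_{s}(y,\cdot)\leq C_{P}\cP_{s+2\Psi(r)}(z,\cdot)$ whenever $B(y,r)\subset U$,
$d(y,z)<\delta r$ and $s\geq\Psi(r)$. Iterating along a geodesic, we obtain for
$n\in\mathbb{N}$
\begin{equation}\label{eq:chain}
\cP_{\Psi(r)}(y,\cdot)\leq C_{P}^{n}\,\cP_{(2n+1)\Psi(r)}(z,\cdot),
\end{equation}
provided that $d(y,z)<n\delta r$ and $B(z,d(y,z)+r)\subset U$.

\section{Localized two-sided bounds of heat kernels for diffusions}\label{sec:HK}

In this section we construct the reference measure and prove the bounds
\begin{equation}\label{eq:HK}
\frac{c_{1}\exp(-\Phi(c_{2}d(x,y),t))}{V(x,\Psi^{-1}(t))}\leq p_{t}(x,y)
\leq\frac{c_{3}\exp(-\Phi(c_{4}d(x,y),t))}{V(x,\Psi^{-1}(t))},
\end{equation}
where we always arrange that $c_{1}\leq c_{3}$ and $c_{2}\geq c_{4}$.
We state the localized result first.

\begin{theorem}\label{thm:local}
Let $U\subset M$ be open and assume \textup{(H)}$^{U}$ and \textup{(E)}$^{U}_{\Psi}$.
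There are constants $\eta,C,c_{1},\dots,c_{4}>0$, depending only on $C_{H},C_{E}$ and the
constants in \eqref{eq:Psi}, with the following property. For each ball $B(o,R)\subset U$
there are a finite Borel measure $\mu$ on $M$ and a Borel function $p_{t}(x,y)$ on
$(0,\infty)\times M\times B(o,\eta R)$ such that:
\begin{itemize}[align=left,leftmargin=*]
\item[\textup{(1)}] $0<V(x,2r)\leq CV(x,r)$ for all $x\in B(o,\eta R)$ and $r>0$;
\item[\textup{(2)}] $\cP_{t}(x,dy)=p_{t}(x,y)\mu(dy)$ on $B(o,\eta R)$ for all $t>0$ and
$x\in M$;
\item[\textup{(3)}] \eqref{eq:HK} holds for all $x,y\in B(o,\eta R)$ and $t\leq\Psi(\eta R)$.
\end{itemize}
\end{theorem}

The global version below contains Theorem \ref{thm:intro} as the case $\Psi(r)=r^{\beta}$.

\begin{theorem}\label{thm:global}
Assume that $M$ is unbounded. Then the following are equivalent.
\begin{itemize}[align=left,leftmargin=*]
\item[\textup{(1)}] \textup{(H)}$^{M}$ and \textup{(E)}$^{M}_{\Psi}$ hold.
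\item[\textup{(2)}] \textup{(PHI)}$^{M}_{\Psi}$ holds.
\item[\textup{(3)}] There is a Borel measure $\mu$ with $0<V(x,2r)\leq CV(x,r)<\infty$ for
all $x\in M$ and $r>0$, with respect to which $X$ has a Borel transition density satisfying
\eqref{eq:HK} for all $t>0$ and $x,y\in M$.
\end{itemize}
In this case $\mu$ can be chosen so that $\mu\cP_{t}=\mu$ for all $t>0$ and $p_{t}(x,y)$ is
continuous in $(t,x,y)$. Every invariant Radon measure is then a constant multiple of $\mu$.
\end{theorem}

\begin{proof}[Proof of Theorem \textup{\ref{thm:local}}]
By Theorem \ref{thm:PHI}, (PHI)$^{U}_{\Psi}$ holds. Set $T:=\Psi(R)$ and
\[
\mu:=\int_{T}^{\infty}e^{-s/T}\cP_{s}(o,\cdot)\,ds,\qquad\text{so that }\mu(M)\leq T.
\]

\emph{Step 1: $\mu$ is almost invariant.} By the semigroup property,
\[
e^{-t/T}\mu\cP_{t}=\mu-\int_{T}^{T+t}e^{-s/T}\cP_{s}(o,\cdot)\,ds.
\]
For $s\in[T,2T]$ and $s'\in[3T,4T]$, (PHI)$^{U}_{\Psi}$ gives
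$\cP_{s}(o,\cdot)\leq C_{P}\cP_{s'}(o,\cdot)$. Averaging over $s'$, we get
$\cP_{s}(o,\cdot)\leq C_{1}T^{-1}\mu$ with $C_{1}:=e^{4}C_{P}$. Therefore
\begin{equation}\label{eq:almost}
(1-C_{1}t/T)\mu\leq\mu\cP_{t}\leq e^{t/T}\mu\qquad\text{for all }t>0,
\end{equation}
the first inequality being trivial for $t>T$.

\emph{Step 2: doubling.} Set $R_{0}:=R/16$ and $U_{0}:=B(o,\frac12R_{0})$, and let $x\in U_{0}$.
For $r\leq R/8$, Lemma \ref{lem:step} and \eqref{eq:almost} give
\[
e^{a_{0}}V(x,\tfrac r2)\geq\mu\cP_{a_{0}\Psi(r)}(B(x,\tfrac r2))\geq c(a_{0})V(x,r).
\]
By Lemma \ref{lem:stay}, $\cP_{s}(o,U_{0})\geq c$ for $s\leq2T$. Hence
$V(x,R_{0})\geq\mu(U_{0})\geq cT\geq c\mu(M)$. These two facts prove the doubling property
for all $x\in U_{0}$ and $r>0$. In particular \eqref{eq:VD} holds.

\emph{Step 3: upper bounds.} Let $x\in U_{0}$, $r<R_{0}$ and $t:=\Psi(r)$. By \eqref{eq:chain},
$\cP_{t}(x,\cdot)\leq C_{P}\cP_{3t}(z,\cdot)$ for all $z\in B(x,\delta r)$.
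Integrating with respect to $\mu(dz)$, we obtain
\[
V(x,\delta r)\cP_{t}(x,\cdot)\leq C_{P}\,\mu\cP_{3t}\leq C\mu.
\]
So Theorem \ref{thm:GK} applies. It gives a density $p_{t}(x,y)$ on
$B_{1}:=B(o,\frac14R_{0})$ satisfying \eqref{eq:GK}, which includes the upper bound in
\eqref{eq:HK}.

We also need to integrate this bound in the \emph{starting} point. Let $y\in B_{1}$ and
$L\geq1$. By \eqref{eq:GK}, \eqref{eq:VD} and \eqref{eq:Phi}, the points $z\in U_{0}$ with
$2^{j}Lr\leq d(z,y)<2^{j+1}Lr$ contribute at most $C(2^{j}L)^{2\alpha}\exp(-c2^{j}L)$ to
$\int p_{t}(z,y)\mu(dz)$. Since $\mu(M)\leq C(R/r)^{\alpha}V(y,r)$, the points $z\notin U_{0}$
contribute at most $C(R/r)^{\alpha}\exp(-cR/r)$. Hence
\begin{equation}\label{eq:tail}
\int_{M\setminus B(y,Lr)}p_{\Psi(r)}(z,y)\,\mu(dz)\leq C\bigl(e^{-cL}+e^{-cR/r}\bigr).
\end{equation}

\emph{Step 4: near-diagonal lower bound.} Fix $L$ so that $Ce^{-cL}\leq\frac18$ in
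\eqref{eq:tail}. Let $x\in B(o,\frac18R_{0})$, $r\leq\eta_{1}R$ and $t:=\Psi(r)$, where
$\eta_{1}$ is a small constant. We choose $\eta_{1}$ so that the right-hand side of
\eqref{eq:tail} is at most $\frac14$, $C_{1}t/T\leq\frac12$ and $B(x,(L+2)r)\subset B_{1}$.
For any Borel set $A\subset B(x,r)$, \eqref{eq:almost} and \eqref{eq:tail} give
\[
\tfrac12\mu(A)\leq\mu\cP_{t}(A)
 \leq\int_{B(x,(L+1)r)}\cP_{t}(z,A)\,\mu(dz)+\tfrac14\mu(A).
\]
With $n:=\lceil(L+1)/\delta\rceil$, \eqref{eq:chain} bounds the integrand by
$C_{P}^{n}\cP_{(2n+1)t}(x,A)$. Thus $\cP_{(2n+1)t}(x,A)\geq c\mu(A)/V(x,r)$.
After renaming the time, we have constants $\varepsilon,\eta_{2}\in(0,1)$ such that
\begin{equation}\label{eq:NLE}
\cP_{t}(x,\cdot)\geq\frac{c\mu}{V(x,\Psi^{-1}(t))}\quad\text{on }B(x,4\varepsilon\Psi^{-1}(t))
\end{equation}
for all $x\in B(o,\frac18R_{0})$ and $t\leq\Psi(\eta_{2}R)$.

\emph{Step 5: chaining.} Let $\eta:=\eta_{2}\wedge\frac1{400}$, $x,y\in B(o,\eta R)$ and
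$t\leq\Psi(\eta R)$. Let $n$ be the least positive integer with
$d(x,y)\leq n\varepsilon\Psi^{-1}(t/n)$; it exists because $\beta_{1}>1$.
If $n\geq2$, then taking $r=\Psi^{-1}(t/(n-1))$ in the definition of $\Phi$ shows that
\[
\Phi(2d(x,y)/\varepsilon,t)\geq2(n-1)-(n-1)=n-1.
\]
The resulting bound on $n$ is trivial for $n=1$. Set $\rho:=\varepsilon\Psi^{-1}(t/n)$ and take
equally spaced points $x=x_{0},\dots,x_{n}=y$ on a geodesic. The balls $B(x_{i},\rho)$ lie in
$B(o,3\eta R)\subset B(o,\frac18R_{0})$. By \eqref{eq:NLE} and \eqref{eq:VD}, for
$z\in B(x_{i},\rho)$ we have $\cP_{t/n}(z,\cdot)\geq c\mu/V(x_{i+1},\rho)$ on $B(x_{i+1},\rho)$.
Hence $\cP_{t}(x,\cdot)\geq c^{n}\mu/V(y,\rho)$ on $B(y,\rho)$.
Also $V(y,\rho)\leq Cn^{\alpha}V(x,\Psi^{-1}(t))$. By the bound on $n$ and \eqref{eq:Phi},
\[
p_{t}(x,\cdot)\geq\frac{c\exp(-\Phi(Cd(x,y),t))}{V(x,\Psi^{-1}(t))}
\qquad\mu\text{-a.e.\ on }B(y,\rho).
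\]
Since $\Phi(Cd(x,\cdot),t)$ is continuous and $M$ has a countable base, the lower bound in
\eqref{eq:HK} holds for $\mu$-a.e.\ $y\in B(o,\eta R)$. Replacing $p_{t}(x,y)$ by its maximum
with this lower bound, in the range specified in (3), makes it hold for every $y$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:global}}]
(1)$\Rightarrow$(2) is Theorem \ref{thm:PHI}.

\smallskip
(2)$\Rightarrow$(1): Let $B=B(x,r)$. Applying (PHI)$^{M}_{\Psi}$ to
$u(t,y):=\PP_{y}[\tau_{B}>t-2\Psi(r)]$, which equals $1$ for $t<2\Psi(r)$, we get
\begin{equation}\label{eq:survive}
\PP_{x}[\tau_{B(x,r)}>2\Psi(r)]\geq C_{P}^{-1}.
\end{equation}
This gives the lower bound in (E)$^{M}_{\Psi}$. Next choose $y$ with $d(x,y)=2r$, and set
$n:=\lceil3/\delta\rceil$. By \eqref{eq:chain} and \eqref{eq:survive}, for every $z\in B$,
\[
\cP_{(2n+1)\Psi(r)}(z,B(y,r))\geq C_{P}^{-n}\cP_{\Psi(r)}(y,B(y,r))\geq C_{P}^{-n-1}.
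\]
As $B(y,r)\cap B=\emptyset$, the Markov property gives $\EE_{x}[\tau_{B}]\leq C\Psi(r)$.
Finally, $h:=\PP_{\cdot}[X_{\tau_{B}}\in A]$ is a time-independent caloric function in $B$.
So the values of $h$ on $B(w,\frac12\delta r)$ are comparable for each $w\in B(x,\frac r2)$.
Chaining along geodesics from $x$ gives (H)$^{M}$.

\smallskip
(3)$\Rightarrow$(2): Let $B:=B(x,\frac r2)$ and $\rho:=\varepsilon r$, with
$\varepsilon\leq\frac14$ so small that $4\Psi(\rho)\leq\Psi(r)$. Let $\nu$ be the restriction of
$\mu$ to $B(x,\rho)$, normalized to have mass one. For $y\in B(x,\rho)$ and
$t\in[\Psi(\rho),2\Psi(\rho)]$, \eqref{eq:HK} gives $\cP_{t}(y,\cdot)\geq2\kappa\nu$ with
$\kappa>0$ independent of $\varepsilon$. If $d(z,x)=\frac r2$ and $s=\Psi(r')\leq2\Psi(\rho)$,
then \eqref{eq:HK}, \eqref{eq:VD} and \eqref{eq:Phi} give
\[
\cP_{s}(z,\cdot)\leq C(r/r')^{\alpha}e^{-cr/r'}\nu\qquad\text{on }B(x,\rho).
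\]
As $r'\leq C\varepsilon r$, this is at most $\kappa\nu$ once $\varepsilon$ is a sufficiently
small constant. By \eqref{eq:DH},
\begin{equation}\label{eq:LLE}
\cP^{B}_{t}(y,\cdot)\geq\kappa\nu\qquad\text{for }y\in B(x,\rho),\ t\in[\Psi(\rho),2\Psi(\rho)].
\end{equation}
Let $u$ be caloric in $Q(t_{0},x,r)$ with $0\leq u\leq1$, and set
$m:=\int u(t_{0}-2\Psi(\rho),\cdot)\,d\nu$. By \eqref{eq:LLE}, $u\geq\kappa m$ and
$1-u\geq\kappa(1-m)$ on $Q(t_{0},x,\rho)$. This proves (O)$^{M}$.
Each $t\in[\frac12\Psi(r),4\Psi(r)]$ is a sum of boundedly many numbers in
$[\Psi(\rho),2\Psi(\rho)]$. So \eqref{eq:LLE} and \eqref{eq:VD} also prove (G)$^{M}$, with
$\delta=\varepsilon/3$. Now apply Proposition \ref{prop:GO}.

\smallskip
(1)$\Rightarrow$(3): Fix $o\in M$. Let $\mu_{R}$ be the measure constructed in
Theorem \ref{thm:local} for $B(o,R)$, normalized by $\mu_{R}(B(o,1))=1$. The normalization
affects neither the conclusions of that theorem nor \eqref{eq:almost} and \eqref{eq:tail}.
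By uniform doubling, $\mu_{R}$ converges vaguely along some sequence $R\to\infty$ to a doubling
measure $\mu$. For fixed $x,r$ and large $R$ in this sequence, $\mu_{R}(B(x,r))$ is comparable to
$\mu(B(x,r))$ with uniform constants. We integrate \eqref{eq:HK} for $\mu_{R}$ against
non-negative continuous functions with compact support and pass to the limit. This gives
\eqref{eq:HK} for $\mu$ as an inequality between measures. By \cite[Proposition 5.6]{GK} there
is a jointly Borel density satisfying the upper bound, and we take its maximum with the lower bound.

\smallskip
\emph{Invariance.} Let $g\geq0$ be continuous with compact support. By \eqref{eq:almost},
$\int\cP_{t}g\,d\mu_{R}\to\int g\,d\mu$. The function $\cP_{t}g$ is continuous by (O)$^{M}$.
By \eqref{eq:tail}, $\limsup_{R}\int_{M\setminus B(o,\rho)}\cP_{t}g\,d\mu_{R}$ tends to $0$ as
$\rho\to\infty$. Hence $\int\cP_{t}g\,d\mu=\int g\,d\mu$, that is, $\mu\cP_{t}=\mu$.\smallskip
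\emph{Continuity.} For Borel $f$ with $|f|\leq1$ let $f_{t}$ be the density of $(f\mu)\cP_{t}$.
By invariance $|f_{t}|\leq1$, and for $\mu$-a.e.\ $y$,
\[
f_{t+s}(y)=\int f_{t}\,dm^{s}_{y},\qquad
\text{where }m^{s}_{y}:=p_{s}(\cdot,y)\mu\text{ has mass one}.
\]
Let $\omega(t,r)$ be the supremum over $w\in M$ of the essential oscillation of $f_{t}$ on
$B(w,r)$. Chaining along geodesics gives $\omega(t,jr)\leq3j\omega(t,r)$ for $j\in\mathbb{N}$.
Let $s=\Psi(r)$ and $y\in B(w,r)$. By \eqref{eq:HK}, $m^{s}_{y}$ dominates
$\kappa\mu|_{B(w,r)}/V(w,r)$ for a constant $\kappa\in(0,1)$. As in \eqref{eq:tail}, it also
satisfies $m^{s}_{y}(M\setminus B(w,Lr))\leq Ce^{-cL}$. Subtracting the dominated measure, which
does not depend on $y$, we find
\[
\omega(t+\Psi(r),r)\leq\Bigl(1-\kappa+C\sum_{j\geq1}je^{-cjL}\Bigr)\omega(t,Lr)
 \leq\Bigl(1-\frac\kappa2\Bigr)\omega(t,Lr)
\]
for a large constant $L$. Enlarge $L$ so that $\sum_{j\geq1}\Psi(L^{-j}r)<\Psi(r)$ for all $r$.
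Iteration then gives $\omega(t,L^{-n}\Psi^{-1}(t))\leq2(1-\kappa/2)^{n}$, so $f_{t}$ has a
H\"older continuous version. Apply this, at time $t/2$, to a multiple of the bounded function
$p_{t/2}(x,\cdot)$. We obtain versions of $p_{t}(x,\cdot)$ that are equicontinuous, locally
uniformly in $(t,x)$, and that satisfy \eqref{eq:HK} everywhere. For fixed $y$, $p_{t}(x,y)$ is
the locally uniform limit of the continuous functions $\cP_{t}(x,B(y,\rho))/V(y,\rho)$ as
$\rho\downarrow0$. Hence $p$ is jointly continuous.

\smallskip
\emph{Uniqueness.} By \eqref{eq:Psi} there is $a\geq1$ such that
$\Phi(2c_{2}\rho,at)\leq\Phi(c_{4}\rho,t)$ for all $\rho,t$. Let $d(y,y')\leq\Psi^{-1}(t)$.
For each $x$, either $d(x,y)\leq2d(x,y')$ or $d(x,y)\leq2\Psi^{-1}(t)$. In both cases
\eqref{eq:HK} gives $p_{t}(x,y')\leq Cp_{at}(x,y)$. An invariant Radon measure is absolutely
continuous with respect to $\mu$, and its density satisfies
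$f=\int f(x)p_{t}(x,\cdot)\mu(dx)$ $\mu$-a.e.\ for each $t$. Letting $t\to\infty$, we get
$\esssup f\leq C\essinf f$. The same applies to $f-\essinf f$, so $f$ is constant.
\end{proof}

\begin{corollary}\label{cor:dual}
Under the equivalent conditions of Theorem \textup{\ref{thm:global}}, let $\mu$ be the invariant
measure and $p$ the continuous heat kernel. Then
$\widehat{\cP}_{t}(y,dx):=p_{t}(x,y)\mu(dx)$ is the transition function of a conservative
diffusion, which also satisfies \textup{(H)}$^{M}$, \textup{(E)}$^{M}_{\Psi}$ and
\textup{(PHI)}$^{M}_{\Psi}$.
\end{corollary}

\begin{proof}
By \eqref{eq:VD} and \eqref{eq:Phi}, \eqref{eq:HK} holds with other constants for $p_{t}(y,x)$
in place of $p_{t}(x,y)$. Together with invariance and continuity, this shows that
$\widehat{\cP}_{t}$ is a conservative Feller semigroup with
$\sup_{y}\widehat{\cP}_{t}(y,M\setminus B(y,\rho))\leq C\exp(-c\rho/\Psi^{-1}(t))$.
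The right-hand side is $o(t)$ as $t\downarrow0$, so the associated process has continuous paths
\cite[Chapter 4, Proposition 2.9]{EK}. Theorem \ref{thm:global} now applies to it.
\end{proof}

\section{Examples of non-symmetric diffusions}\label{sec:examples}

The exit time condition can often be checked with elementary test functions.
In such cases Theorem \ref{thm:global} reduces the parabolic theory to the elliptic one.

\begin{example}\label{exmp:Carnot}
Let $M$ be a Carnot group with its Carnot--Carath\'eodory metric and orthonormal horizontal
frame $Y_{1},\dots,Y_{m}$. Let $X$ be generated by $\mathcal{L}=\sum_{i,j}a_{ij}(x)Y_{i}Y_{j}$,
where the matrix $(a_{ij})$ is smooth and symmetric with eigenvalues in $[\lambda,\lambda^{-1}]$.
Let $\pi$ be the projection onto the horizontal coordinates. The function
$f:=|\pi(\cdot)-\pi(x)|^{2}$ satisfies $\mathcal{L}f\geq2m\lambda$, and $f\leq r^{2}$ on $B(x,r)$.
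Translating and dilating a fixed bump function gives $\chi$ supported in $B(x,r)$ with
$\chi(x)=1$ and $|\mathcal{L}\chi|\leq Cr^{-2}$. By Dynkin's formula,
$\EE_{x}[\tau_{B(x,r)}]$ is comparable to $r^{2}$, and $X$ is conservative.

Hence the elliptic Harnack inequality for $\mathcal{L}$, its parabolic Harnack inequality, and
two-sided Gaussian bounds with respect to a doubling invariant measure are all equivalent.
The constants in these implications do not depend on the smoothness of $(a_{ij})$.
For $M=\mathbb{R}^{n}$ this derives the time-independent case of the parabolic results of
\cite{KS,Esc} from the elliptic Harnack inequality. On the Heisenberg group the elliptic
inequality is known under a restriction on the ellipticity ratio \cite{GuT}.
\end{example}

We conclude with diffusions that satisfy two-sided bounds and spread faster than Brownian motion.
The space is a variant of the diamond graphs of \cite{LP}. The idea of introducing a bias at the
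junction points of a self-similar set goes back to Kumagai's non-symmetric diffusions on the
Sierpi\'nski gasket \cite{Kum}.

\begin{theorem}\label{thm:example}
For each $\beta\in(1,2)$ there is a conservative diffusion on an unbounded metric graph, with
edges of length one and degrees at most three, that satisfies the conditions of
Theorem \textup{\ref{thm:global}} with $\Psi(r)=r^{2}\wedge r^{\beta}$.
In particular its heat kernel satisfies \eqref{eq:HK-intro} whenever $t\geq\max\{1,d(x,y)\}$.
\end{theorem}

\begin{proof}
\emph{Step 1: the generating graph.} Let $m\geq2$, $L:=m+2$ and $q\in[\frac12,1]$.
Take an oriented cycle of length $2m$ with antipodal vertices $b_{0},b_{1}$. Join $b_{i}$ by an
edge to a new vertex $e_{i}$, called a \emph{terminal}, and call the resulting graph $G_{1}$.
At each vertex of the cycle we give the incident edges weights with sum one. At $b_{i}$ the
forward, backward and terminal edges have weights $\frac23q$, $\frac23(1-q)$ and $\frac13$.
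At the other vertices the forward and backward edges have weights $q$ and $1-q$.
The half-turn of the cycle preserves the weights and exchanges the terminals.

Let $N(q)$ be the mean number of steps needed to reach $e_{1}$ by the walk with these weights,
started and reflected at $e_{0}$. It is continuous on $[\frac12,1]$. For $q=\frac12$ the walk is
simple, and the commute time identity gives
\[
N(\tfrac12)=(2m+2)\bigl(2+\tfrac m2\bigr)>L^{2}.
\]
For $q=1$ the mean hitting times $n_{i}$ of $e_{1}$ from $b_{i}$ solve
\[
n_{0}=\tfrac13(2+n_{0})+\tfrac23(m+n_{1}),\qquad n_{1}=\tfrac13+\tfrac23(m+n_{0}),
\]
so $N(1)=1+n_{0}=5m+5$. Fix $m$ with $5m+5<L^{\beta}$, and then $q\in(\frac12,1)$ with
$N(q)=L^{\beta}$.

\emph{Step 2: the diffusion.} Form $G_{k+1}$ by replacing each edge of $G_{k}$ with a copy of
$G_{1}$, glued at its terminals. An edge at an old vertex is replaced by exactly one new edge at
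that vertex, which inherits its weight. By the symmetry of $G_{1}$, the direction in which a copy
is inserted is immaterial. Equivalently, $G_{k+1}$ is $G_{1}$ with each edge replaced by a copy of
$G_{k}$. Identify $G_{k}$ with the copy containing $e_{0}$, and let $M$ be the increasing union of
the $G_{k}$, with edges of length one and with weight one at $e_{0}$.
Let $X$ be Brownian motion on $M$ whose excursions from each vertex choose an edge according to
the weights \cite{FW}. It is a conservative diffusion.

For $k\geq0$, the \emph{$k$-cells} are the copies of $G_{k}$ composing $M$, where $G_{0}$ is one
edge, and we set $\ell_{k}:=L^{k}$. For $k<0$ they are the intervals obtained by dividing each edge
into pieces of length $\ell_{k}:=2^{k}$; at the new division points both weights are $\frac12$.
Let $W_{k}$ be the set of terminals of $k$-cells. Every point of a $k$-cell lies on a shortest path
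between its terminals, which has length $\ell_{k}$. So $k$-cells have diameter $\ell_{k}$, and
distinct points of $W_{k}$ are at distance at least $\ell_{k}$.

We claim that, \emph{from any $w\in W_{k}$, the first $k$-cell crossed by $X$ is distributed
according to the weights at $w$, and the mean time until this crossing is completed is
$\Psi(\ell_{k})$.} For $k\leq0$ this holds because the distance from $w$ is, up to that time, a
reflecting Brownian motion. Assume the claim for some $k\geq0$, and let $w\in W_{k+1}$.
Each excursion from $w$ of the walk induced on $W_{k}$ chooses a $(k+1)$-cell according to the
weights. It then evolves in that cell with a law that does not depend on the choice. Hence the first
cell crossed has the asserted distribution, and the number of steps has mean $N(q)$. Each step has
conditional mean duration $\Psi(\ell_{k})$ given the past, so the total mean time is
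$N(q)\Psi(\ell_{k})=\Psi(\ell_{k+1})$. This proves the claim.

\emph{Step 3: exit times.} From any point of $W_{k-1}$, the walk on $W_{k-1}$ reaches $W_{k}$ in a
bounded mean number of steps. Summing over levels, we see that the mean hitting time of $W_{k}$
from any point of $M$ is at most $C\Psi(\ell_{k})$. Given $B=B(x,r)$, let $k$ be minimal with
$\ell_{k}\geq2r$. After hitting $W_{k}$ and crossing one $k$-cell, $X$ has left $B$, so
$\EE_{x}[\tau_{B}]\leq C\Psi(r)$. Now let $k$ be maximal with $\ell_{k}\leq r/8$. Then $X$ stays in
$B$ until it has hit $W_{k}$ and crossed one $k$-cell, so
$\EE_{x}[\tau_{B}]\geq\Psi(\ell_{k})\geq c\Psi(r)$. This proves (E)$^{M}_{\Psi}$.

\emph{Step 4: the elliptic Harnack inequality.} Keep this last choice of $k$, and let
$h:=\PP_{\cdot}[X_{\tau_{B}}\in A]$. On a $k$-cell meeting $B(x,\frac r2)$, the values of $h$ lie
between its values at the two terminals. At each such terminal, $h$ is the weighted average of its
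values at the neighboring points of $W_{k}$. The weights are bounded below because $q<1$, so the
values of $h$ on the cell are comparable. A geodesic from $x$ to a point of $B(x,\frac r2)$ runs
through a bounded number of $k$-cells. This proves (H)$^{M}$.

Finally, let $t\geq\max\{1,d(x,y)\}$ and $a>0$. Then $\Psi^{-1}(t)=t^{1/\beta}$. In the supremum
defining $\Phi(ad(x,y),t)$, replacing $\Psi(r)$ by $r^{\beta}$ can only increase the value.
It changes the value by at most a factor depending on $a$ and $\beta$, since the supremum for
$r^{\beta}$ is attained at $r\geq c(a,\beta)$ when $d(x,y)>0$, and $\Psi(r)$ is comparable to
$r^{\beta}$ in that range. So \eqref{eq:HK} reduces to \eqref{eq:HK-intro}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} M.~T. Barlow and R.~F. Bass, \emph{Brownian motion and harmonic analysis on
Sierpinski carpets}, Canad. J. Math. \textbf{51} (1999), 673--744.

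\bibitem{BGK} M.~T. Barlow, A.~Grigor'yan and T.~Kumagai, \emph{On the equivalence of parabolic
Harnack inequalities and heat kernel estimates}, J. Math. Soc. Japan \textbf{64} (2012), 1091--1146.

\bibitem{BP} M.~T. Barlow and E.~A. Perkins, \emph{Brownian motion on the Sierpi\'nski gasket},
Probab. Theory Related Fields \textbf{79} (1988), 543--623.

\bibitem{Bau} P.~Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and
their adjoints}, Ark. Mat. \textbf{22} (1984), 153--173.

\bibitem{EB} S.~Eriksson-Bique, \emph{On the resistance conjecture}, preprint, arXiv:2602.05477.

\bibitem{Esc} L.~Escauriaza, \emph{Bounds for the fundamental solutions of elliptic and parabolic
equations in nondivergence form}, Comm. Partial Differential Equations \textbf{25} (2000), 821--845.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz, \emph{Markov Processes: Characterization and
Convergence}, Wiley, 1986.

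\bibitem{FS} E.~B. Fabes and D.~W. Stroock, \emph{A new proof of Moser's parabolic Harnack
inequality using the old ideas of Nash}, Arch. Rational Mech. Anal. \textbf{96} (1986), 327--338.

\bibitem{FW} M.~I. Freidlin and A.~D. Wentzell, \emph{Diffusion processes on graphs and the
averaging principle}, Ann. Probab. \textbf{21} (1993), 2215--2245.

\bibitem{Gri} A.~Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds},
Mat. Sb. \textbf{182} (1991), 55--87.

\bibitem{GK} A.~Grigor'yan and N.~Kajino, \emph{Localized upper bounds of heat kernels for
diffusions via a multiple Dynkin-Hunt formula}, Trans. Amer. Math. Soc. \textbf{369} (2017),
1025--1060; arXiv:1502.00213.

\bibitem{GT02} A.~Grigor'yan and A.~Telcs, \emph{Harnack inequalities and sub-Gaussian estimates
for random walks}, Math. Ann. \textbf{324} (2002), 521--556.

\bibitem{GT12} A.~Grigor'yan and A.~Telcs, \emph{Two-sided estimates of heat kernels on metric
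measure spaces}, Ann. Probab. \textbf{40} (2012), 1212--1284.

\bibitem{GuT} C.~E. Guti\'errez and F.~Tournier, \emph{Harnack inequality for a degenerate
elliptic equation}, Comm. Partial Differential Equations \textbf{36} (2011), 2103--2116.

\bibitem{HS} W.~Hebisch and L.~Saloff-Coste, \emph{On the relation between elliptic and parabolic
Harnack inequalities}, Ann. Inst. Fourier \textbf{51} (2001), 1437--1481.

\bibitem{IL} H.~Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order
elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{KS} N.~V. Krylov and M.~V. Safonov, \emph{A property of the solutions of parabolic
equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 161--175.

\bibitem{Kum} T.~Kumagai, \emph{Rotation invariance and characterization of a class of self-similar
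diffusion processes on the Sierpinski gasket}, in: Algorithms, Fractals, and Dynamics, Plenum, 1995.

\bibitem{LP} U.~Lang and C.~Plaut, \emph{Bilipschitz embeddings of metric spaces into space forms},
Geom. Dedicata \textbf{87} (2001), 285--307.

\bibitem{LiSun} B.~Li and Y.~Sun, \emph{Near-diagonal lower bounds do imply sub-Gaussian upper
bounds for heat kernels: where analysis meets probability}, preprint, arXiv:2611.39189.

\bibitem{Lie} J.~Lierl, \emph{Parabolic Harnack inequality on fractal-type metric measure
Dirichlet spaces}, Rev. Mat. Iberoam. \textbf{34} (2018), 687--738.

\bibitem{LS} J.~Lierl and L.~Saloff-Coste, \emph{Parabolic Harnack inequality for time-dependent
non-symmetric Dirichlet forms}, J. Math. Pures Appl. \textbf{140} (2020), 1--66.

\bibitem{Lin} T.~Lindvall, \emph{Lectures on the Coupling Method}, Wiley, 1992.

\bibitem{Mur} M.~Murugan, \emph{On the length of chains in a metric space}, J. Funct. Anal.
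\textbf{279} (2020), 108627.

\bibitem{Sal} L.~Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities},
Internat. Math. Res. Notices (1992), no.~2, 27--38.

\bibitem{Stu} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces II. Upper Gaussian estimates
for the fundamental solutions of parabolic equations}, Osaka J. Math. \textbf{32} (1995), 275--312.

\end{thebibliography}

\end{document}
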